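# A Non-Convex Ginzburg–Landau Model out of Equilibrium: Local Equilibrium and Central Limit Theorem in Every Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the conservative Ginzburg–Landau dynamics on the discrete torus of side $N$ in dimension $d\ge1$, started from a product measure with a smooth density profile. The potential need not be convex: the quartic double well, and every polynomial of positive even degree with positive leading coefficient, are allowed. We first prove that, on finitely many mesoscopic balls, the probability of any event is bounded by a power of its probability under local equilibrium, up to a superpolynomially small error. We then prove the Boltzmann–Gibbs principle with a polynomial rate. We deduce that, in every dimension, the density fluctuation field centred at its mean converges in law, as $N\to\infty$, to the Gaussian solution of the linearized hydrodynamic equation driven by a conservative white noise.

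**Keywords:** Ginzburg–Landau model; Non-equilibrium fluctuations; Boltzmann–Gibbs principle; Central limit theorem.

## 1 Introduction

The works of Guo, Papanicolaou and Varadhan [11], Fritz [10] and Yau [21] show that a nonlinear heat equation is the law of large numbers limit of the Ginzburg–Landau model. In equilibrium, the associated central limit theorem follows from the Boltzmann–Gibbs principle of Brox and Rost [5]; see Zhu [22] and Chapter 11 of [15]. Out of equilibrium it is a long-standing problem, recorded as Conjecture II.3.6 in Spohn's book [20] (see the discussion in [14]).

Apart from models with a duality, such as [19], the known results concern low dimensions. Chang and Yau [6] treated the Ginzburg–Landau model for $d=1$. Jara and Menezes [14] treated weakly asymmetric exclusion for $d\le3$. Recently Landim and Sethuraman [17] treated gradient exclusion processes for $d\le3$, and they list $d\ge4$ as open. The last two works need a relative entropy of order $o(N^{d/2})$ with respect to local equilibrium, and their estimates do not give this for $d\ge4$.

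In this paper we prove the central limit theorem for the Ginzburg–Landau model in every dimension. We assume neither convexity nor a small oscillation of the profile. In particular the dynamics need not preserve order, and the linearized microscopic equation need not be parabolic.

More precisely, let $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$. For a bond $b=(x,x+e_i)$ put $\nabla_bh=h_{x+e_i}-h_x$. Let $\nabla^*$ be the adjoint of $\nabla$, and $\Delta=-\nabla^*\nabla$. The spins $\phi_x(t)\in\mathbb R$ solve
$$d\phi=\Delta V'(\phi)\,dt+\sqrt2\,\nabla^*d\mathsf B,\tag{1.1}$$
where the $\mathsf B_b$ are independent standard Brownian motions. We make the following assumption throughout.

**Assumption (H0).** The potential $V\in C^2(\mathbb R)$ is the sum of a bounded function and a uniformly convex $C^2$ function. For some $C,p>0$,
$$-C\le V''(s)\le C(1+|s|)^p,\qquad |V'(s)|\le C(1+|V(s)|).$$

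Let $\pi_\lambda$ be the probability measure proportional to $e^{\lambda s-V(s)}ds$. Let $\lambda(\rho)$ be the parameter for which its mean is $\rho$, and put $a(\rho)=\lambda'(\rho)=1/\mathrm{Var}(\pi_{\lambda(\rho)})$. Fix $T>0$ and a smooth function $\rho_0$ on the unit torus $\mathbb T^d$. Let $\rho$ be the smooth solution [16] of
$$\partial_t\rho=\Delta\lambda(\rho),\qquad \rho(0,\cdot)=\rho_0 .$$
For $0\le t\le TN^2$ we set
$$\rho_x(t)=\rho(t/N^2,x/N),\quad \lambda_x=\lambda(\rho_x),\quad a_x=a(\rho_x),\quad \nu_t=\bigotimes_x\pi_{\lambda_x(t)} .$$
We assume that $\phi(0)$ has law $\nu_0$ and is independent of $\mathsf B$. The fluctuation field is
$$Y^N_t(f)=N^{-d/2}\sum_xf(x/N)\big(\phi_x(N^2t)-\mathbb E\phi_x(N^2t)\big).$$
Our main result, Theorem 6.1, is that $Y^N$ converges to the solution of
$$\partial_tY=\Delta(a(\rho)Y)+\sqrt2\,\mathrm{div}\,\dot{\mathcal W},$$
where $\dot{\mathcal W}$ is a vector space-time white noise.

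Unlike [14, 17], we only consider product initial laws, and we centre at the mean. For $d\ge4$ one cannot centre at $\rho$. Already for $V(s)=s^2/2$ and $\rho_0(y)=\cos 2\pi y_1$, the discretization error gives the field centred at $\rho$ a mean of order $N^{d/2-2}$.

Several earlier ideas enter the proof. We use Yau's entropy method [21], the entropy balance of marginals of Holley and Stroock [12], and an iteration over scales in the manner of Avellaneda and Lin [2]. Lemma 4.2 is the cut-off estimate of Janvresse, Landim, Quastel and Yau [13]; see also [18]. Our expansion in products of fields is related to the $v$-function method [7]. In the last step we combine the mild form of the fluctuation equation with compact embeddings of negative Sobolev spaces, as Fernandez and Méléard [8] and Bowong, Emakoua and Pardoux [4] do for mean-field systems.

Section 2 collects standard tools. In Section 3 we prove the local equilibrium estimate, and in Section 4 we expand the equilibrium semigroup to arbitrary order. These two results give the Boltzmann–Gibbs principle in Section 5 and the central limit theorem in Section 6. Two auxiliary lemmas are proved in the Appendix.

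**Notation.**

- We put $\bar\phi_x=\phi_x-\rho_x$, $\psi_x=V'(\phi_x)-\lambda_x$ and $W_x=\psi_x-a_x\bar\phi_x$. Under $\nu_t$, $\psi_x$ is centred and $\nu_t(\psi_x\bar\phi_x)=1$, so $W_x$ is orthogonal to $1$ and to $\bar\phi_x$. Moreover
$$d\bar\phi=\big(\Delta(a\bar\phi+W)+\mathsf r\big)dt+\sqrt2\,\nabla^*d\mathsf B,\qquad \mathsf r_x=\Delta\lambda_x-\dot\rho_x=O(N^{-4}).\tag{1.2}$$
- We write $\partial_x=\partial/\partial\phi_x$, and $D_b=\partial_y-\partial_x$ for $b=(x,y)$. The scalar product of $\ell^2$ is $\langle\cdot,\cdot\rangle$.
- $\mathcal F_\Lambda$ is the $\sigma$-field of the spins in $\Lambda$, and $(\mathcal G_t)$ is the filtration of $\phi(0)$ and $\mathsf B$.
- $B(z,L)$ is a Euclidean ball of $\mathbb T_N$. Given centres $z_1,\dots,z_k$, we put $S_L=\bigcup_iB(z_i,L)$.
- The *cells of size $m$* form a fixed partition of $\mathbb T_N$ into rectangles with sides in $[m,2m]$.
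- A *factor* of scale $\ell$ and centre $z$ is a sum $\ell^{-d/2}\sum_xc_x\bar\phi_x$ with $|c|\le1_{B(z,\ell)}$. A *$W$-factor* is the same sum with $W_x$ in place of $\bar\phi_x$. A *monomial* is a product of factors of the same scale. A *defect* is such a product in which exactly one factor is replaced by a $W$-factor. The *degree* is the total number of factors.
- A quantity is *negligible* if it is $O(N^{-n})$ for every $n$. Constants $c,C>0$ never depend on $N$, which is taken large.

## 2 Preliminaries

**Proposition 2.1** (Bakry–Émery, Holley–Stroock, Otto–Villani; see [3]). *Uniformly in $\lambda\in\mathbb R$, the measure $\pi_\lambda$ satisfies the Poincaré inequality. For every probability measure $\zeta=g\pi_\lambda$,*
$$c\,\mathsf W_2(\zeta,\pi_\lambda)^2\le \mathrm{Ent}(\zeta|\pi_\lambda)\le C\int|(\log g)'|^2d\zeta ,$$
*where $\mathsf W_2$ is the Wasserstein distance.*

By (H0), $V'$ also has a finite exponential moment of small order under $\pi_\lambda$, locally uniformly in $\lambda$.

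**Proposition 2.2** (see [9], and Chapter 10 of [1]). *Let $dX=\mathsf b_t\,dt+\sqrt{2\mathsf A}\,d\mathsf B$ in a Euclidean space, on a bounded time interval. Assume that $\mathsf A$ is constant and positive definite, that $\mathsf b$ is adapted with $\mathbb E\int|\mathsf b_t|^2dt<\infty$, and that $X_0$ has finite entropy and second moment. Then the density $m_t$ of $X_t$ has a time-integrable Fisher information. The map $t\mapsto\int m_t\log m_t$ is absolutely continuous, with derivative*
$$\mathbb E\big[(\mathsf b_t-\mathsf A\nabla\log m_t(X_t))\cdot\nabla\log m_t(X_t)\big].$$

The *closed dynamics* in $\Lambda\subset\mathbb T_N$ is obtained from (1.1) by keeping only the bonds contained in $\Lambda$. It is reversible for every product $\nu$ of measures $\pi_\lambda$ whose parameter is constant on each component of $\Lambda$. Its Dirichlet form is $\mathcal E(F)=\sum_{b\subset\Lambda}\nu((D_bF)^2)$.

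**Lemma 2.3.** *For every $q$ we have $\|\phi_x(t)\|_{L^q}\le C_qN^{d/2}$. There is $n_0$ such that, on any given time interval of length $N^{-n_0}$, no spin moves by more than $1/N$, outside an event of negligible probability. The same holds for a closed dynamics started from the restriction of $\phi(t_*)$, for any $t_*$.*

*Proof.* The density of $\nu_0$ with respect to $\pi_0^{\otimes\mathbb T_N}$ has $L^2$ norm at most $e^{CN^d}$. This bound is preserved by both dynamics and by taking marginals. Hence $\mathbb Ee^{c\phi_x^2}\le e^{CN^d}$, which gives the moment bound. The drift thus has $L^q$ norm at most $C_qN^{(p+1)d/2}$, and Markov's inequality gives the second claim. ∎

Under a product measure, let $\mathsf E_x$ denote integration over $\phi_x$. We use the orthogonal decomposition
$$F=\sum_XF_X,\qquad F_X=\prod_{x\in X}(1-\mathsf E_x)\prod_{x\notin X}\mathsf E_x\,F .$$
We put $F_{\le n}=\sum_{|X|\le n}F_X$, and we recall that
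$$\sum_x\|(1-\mathsf E_x)F\|^2=\sum_X|X|\,\|F_X\|^2.\tag{2.1}$$

## 3 Local Equilibrium on Mesoscopic Sets

Put $\alpha=1/(2d+4)$, $\gamma=\alpha/(d+2)$ and $c_0=\gamma/d$. This section is devoted to the following result.

**Theorem 3.1.** *For every $k$ there are $\theta,C>0$ with the following property. Let $t\le TN^2$, and let $S$ be a union of at most $k$ balls of radius $N^{c_0}$. Let $\nu=\bigotimes_{x\in S}\pi_{\lambda'_x}$ with $|\lambda'_x-\lambda_x(t)|\le N^{-1/2}$. Then every $\mathcal A\in\mathcal F_S$ satisfies*
$$\mathbb P(\phi(t)\in\mathcal A)\le C\nu(\mathcal A)^\theta+\epsilon_N,$$
*where $\epsilon_N$ is negligible and does not depend on $t,S,\nu,\mathcal A$.*

We condition the process on an arbitrary event, and then:

- write the evolution of the entropy of each marginal;
- split this entropy into contributions of single sites;
- bound the total entropy;
- show that the entropy density is almost a subsolution of a heat equation, so that it cannot concentrate.

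Put $A_N=(\log N)^{2p}$, $l=\lceil(\log N)^{8p+8}\rceil$ and $\eta=l^{-1/4}$. Note that $\eta A_N\to0$ and $\eta^{-1}A_Nl^{-d}\to0$. Let $\sigma$ be the first time at which some $|\phi_x|$ is at least $\log N$, or the average of $\psi$ over some cube of side $l$ is at least $\eta$ in absolute value.

Fix $t_0\le TN^2$ and an event $\mathcal B\in\mathcal G_{t_0}$ of positive probability, contained in $\{\sigma>t_0\}$. Put $\mathbb Q=\mathbb P(\cdot|\mathcal B)$ and $\mathfrak h=-\log\mathbb P(\mathcal B)$. In Subsections 3.1–3.4 we have $t\le t_0$, expectations and $L^2$ norms refer to $\mathbb Q$, and all estimates are uniform in $t_0$ and $\mathcal B$.

### 3.1 Evolution equation of the entropy of a marginal

By Girsanov's theorem (see [9]), under $\mathbb Q$ the drift of $\phi$ is $\Delta\psi+\nabla^*\xi$, where $\xi=\beta-\nabla\lambda$, the process $\beta$ is adapted, and
$$\mathrm{Ent}(\mathbb Q_0|\nu_0)+\tfrac14\int_0^{t_0}\sum_b\|\beta_b\|^2dt=\mathfrak h .\tag{3.1}$$
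Let $f_\Lambda$ be the density of $\phi_\Lambda(t)$ with respect to the marginal of $\nu_t$, and let $H_\Lambda(t)$ be the corresponding relative entropy. For $\Lambda\ne\mathbb T_N$ define
$$u^\Lambda_x=\partial_x\log f_\Lambda\quad(x\in\Lambda),\qquad u_x^\Lambda=\mathbb E[\psi_x|\mathcal F_\Lambda]\quad(x\notin\Lambda).$$
Integration by parts gives
$$\mathbb E[u_x^{\Lambda'}|\mathcal F_\Lambda]=u_x^\Lambda\qquad(\Lambda\subset\Lambda').\tag{3.2}$$
The restriction of $-\Delta$ to $\Lambda$ is positive definite, so Proposition 2.2 applies to $\phi_\Lambda$. We add Itô's formula for $\sum_{x\in\Lambda}(V(\phi_x)-\lambda_x\phi_x)$ and integrate its second order term by parts. For almost every $t$ this gives
$$\dot H_\Lambda=\sum_b\mathbb E\big[(\xi_b-\nabla_bu^\Lambda)\,\nabla_b(1_\Lambda u^\Lambda)\big]-\sum_{x\in\Lambda}\dot\lambda_x\mathbb E\bar\phi_x .\tag{3.3}$$
For $\Lambda=\mathbb T_N$ we first condition on the conserved total mass. Then (3.3) holds with $D_b\log f_{\mathbb T_N}$ in place of both gradients. The conditional expectation of this variable given $\mathcal F_{\Lambda}$ is $\nabla_bu^{\Lambda}$, for every $\Lambda\neq\mathbb T_N$.

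A bond contained in $\Lambda$ contributes to (3.3) at most
$$-\tfrac12\|\nabla_bu^\Lambda\|^2+\tfrac12\|\xi_b\|^2.\tag{3.4}$$
For a bond joining $x\in\Lambda$ to $y\notin\Lambda$, we use
$$(u_y-u_x)u_x=\tfrac12(u_y^2-u_x^2)-\tfrac12(u_y-u_x)^2,\qquad |u_x|\le|u_y|+|u_y-u_x|.$$
Such a bond contributes at most
$$\tfrac12\big(\|u^\Lambda_y\|^2-\|u^\Lambda_x\|^2\big)+\|\xi_b\|\,\|u^\Lambda_y\|+\tfrac12\|\xi_b\|^2.\tag{3.5}$$

### 3.2 Conditional entropies

Let $\prec$ be a total order on a set of sites. Put $\Lambda_x^-=\{y\prec x\}$, $\Lambda_x=\Lambda_x^-\cup\{x\}$, and
$$h_x=H_{\Lambda_x}-H_{\Lambda_x^-},\qquad m_x=u_x^{\Lambda_x^-},\qquad q_x=\|m_x\|^2,\qquad \mathsf e_x=\|u_x^{\Lambda_x}-m_x\|^2 .$$
Let $\zeta$ be the conditional law of $\phi_x$ given $\mathcal F_{\Lambda_x^-}$. We drop the index $x$, and set $\hat h=\mathrm{Ent}(\zeta|\pi_\lambda)$ and $\hat{\mathsf e}=\zeta((u_x^{\Lambda_x}-m)^2)$. Thus $h_x=\mathbb E\hat h$ and $\mathsf e_x=\mathbb E\hat{\mathsf e}$.

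**Lemma 3.2.** *We have*

(a) $m^2\le CA_N\hat h$ *and* $\zeta(\bar\phi)^2\le C\hat h$;

(b) $|m^2-2a\hat h|\le C\big(\hat{\mathsf e}+|m|\sqrt{\hat{\mathsf e}}+m^2\min(|m|,1)\big)$;

(c) $|\zeta(W)|\le C\big(\hat h+\min(1,\sqrt{\hat{\mathsf e}})\big)$.

*Proof.* We have $m=\zeta(V')-\pi_\lambda(V')$, and $\zeta$ is carried by $[-\log N,\log N]$. An optimal coupling, (H0) and Proposition 2.1 give (a).

The Fisher information of $\zeta$ relative to $\pi_{\lambda+m}$ is $\hat{\mathsf e}$. Hence $\mathrm{Ent}(\zeta|\pi_{\lambda+m})\le C\hat{\mathsf e}$, and the difference $\delta$ between the means of $\zeta$ and $\pi_{\lambda+m}$ satisfies $\delta^2\le C\hat{\mathsf e}$. Furthermore
$$\hat h=\mathrm{Ent}(\zeta|\pi_{\lambda+m})+m\delta+\int_0^my\,\mathrm{Var}(\pi_{\lambda+y})\,dy .$$
The variance is bounded on $\mathbb R$ and smooth, so (b) follows.

For the same reason, $|\zeta(W)|=|m-a\zeta(\bar\phi)|\le C(\min(m^2,|m|)+\sqrt{\hat{\mathsf e}})$. The entropy inequality and the exponential moment of $V'$ give $\min(m^2,|m|)\le C\hat h$ and $|\zeta(W)|\le C(1+\hat h)$. This proves (c). ∎

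**Lemma 3.3.** *Let $\Lambda\ne\mathbb T_N$ be an initial segment of the order, let $n\ge1$, and put $\mathcal D=\sum_{b\subset\Lambda}\|\nabla_bu^\Lambda\|^2$. Let $\mathcal R$ be a set of sites such that, for each $x\in\mathcal R$:*

- *the cube $x+[-3n,3n]^d$ is contained in $\Lambda$;*
- *the cube $x+[-n,n]^d$ contains a cube $\mathcal C_x$ of side $n$ whose sites all come after $x$.*

*Then*
$$\sum_{x\in\mathcal R}\mathsf e_x\le C\big(A_Nn^{-d}H_\Lambda+n^{d+1}\mathcal D\big).\tag{3.6}$$
*If $n=l$, then also*
$$\sum_{x\in\mathcal R}|q_x-2a_xh_x|\le o(1)H_\Lambda+Cl^{d+2}\mathcal D.\tag{3.7}$$

*Proof.* Let $K$ be a cell of size $n$ meeting $\mathcal R$, and let $z$ be the last site of $K\cap\mathcal R$. Let $\mathcal D_K$ be the part of $\mathcal D$ coming from $z+[-3n,3n]^d$. By (3.2) and Cauchy–Schwarz along a path, for $x,y$ in this cube and $\Lambda'\subset\Lambda$,
$$\|u_x^{\Lambda'}-u_y^{\Lambda'}\|^2\le Cn\mathcal D_K.\tag{3.8}$$
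The variables $u_z^{\Lambda_x}-u_z^{\Lambda_x^-}$, $x\in K\cap\mathcal R$, are orthogonal martingale increments. Hence
$$\sum_{x\in K\cap\mathcal R}\mathsf e_x\le2\|u_z^{\Lambda_z}\|^2+Cn^{d+1}\mathcal D_K .$$
For $y\in\mathcal C_z$ we have $\Lambda_z\subset\Lambda_y^-$. So (3.8), (3.2) and Lemma 3.2(a) give
$$\|u_z^{\Lambda_z}\|^2\le2q_y+Cn\mathcal D_K\le CA_Nh_y+Cn\mathcal D_K .$$
We average over $y\in\mathcal C_z$ and sum over the cells, whose neighbourhoods have bounded overlap. This gives (3.6).

Now let $n=l$, and let $\tilde m_x$ be the average of $u_y^{\Lambda_x^-}$ over $y\in\mathcal C_x$. It is a conditional expectation of the average of $\psi$ over $\mathcal C_x$, so $|\tilde m_x|\le\eta$. Therefore
$$m_x^2\min(|m_x|,1)\le2\eta m_x^2+4(m_x-\tilde m_x)^2 .$$
We insert this in Lemma 3.2(b), together with $|m|\sqrt{\hat{\mathsf e}}\le\eta m^2+\eta^{-1}\hat{\mathsf e}$. Then (3.7) follows from Lemma 3.2(a), (3.6) and (3.8). ∎

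### 3.3 The total entropy

**Proposition 3.4.** *We have $H_{\mathbb T_N}(t)\le C(\mathfrak h+N^{d-\alpha})$.*

*Proof.* Write $H=H_{\mathbb T_N}$. Order the sites by their first coordinate $x_1\in\{1,\dots,N\}$, breaking ties in a fixed way. We apply Lemma 3.3 with
$$\Lambda=\{x_1<N\},\qquad n=\lfloor N^{1/(d+2)}\rfloor,\qquad \mathcal R=\{3n<x_1<N-3n\}.$$
We have $\mathbb ED_b\log f_{\mathbb T_N}=\mathbb E\nabla_b\psi$ and $\dot\lambda_x=a_x\Delta\lambda_x+O(N^{-4})$. So (3.3) gives
$$\dot H\le-\tfrac12\mathcal D+\tfrac12\sum_b\|\beta_b\|^2+\sum_x\Delta\lambda_x\,\mathbb EW_x+CN^{-4}(N^d+H).$$
By Lemma 3.2(c), the bound $\sqrt{\mathsf e_x}\le n^{-1/2}+n^{1/2}\mathsf e_x$, and (3.6),
$$\sum_x|\mathbb EW_x|\le C\big(H+nN^{d-1}+n^{-1/2}N^d+n^{d+3/2}\mathcal D\big).$$
Since $|\Delta\lambda_x|\le CN^{-2}$, the last term is absorbed by $-\frac12\mathcal D$. Gronwall's lemma and (3.1) finish the proof. ∎

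### 3.4 Decay of the entropy from one scale to the next

Fix centres $z_1,\dots,z_k$, and put $\Phi(r)=\sup_{t\le t_0}H_{S_r}(t)$. This is a nondecreasing function of $r$.

**Proposition 3.5.** *There is a constant $M\ge8$ with the following property. If $N^{c_0}\le r\le N^{1-\gamma}$, and no distance $|z_i-z_j|$ lies in $(r,4Mr]$, then*
$$\Phi(r)\le M^{-d+\gamma}\Phi(Mr)+C(\mathfrak h+r^{d+2}N^{-2}).$$

*Proof.* **The weight.** Being at distance at most $r$ is an equivalence relation on the centres. We keep one centre $z_i$ in each class. The balls $B(z_i,2r)$ then cover $S_r$, and the balls $B(z_i,Mr)$ are disjoint. Call the union of the latter $U$.

Fix $t_1\le t_0$. Put $\Theta=M^{2-\gamma/d}$, $t_2=\max(t_1-\Theta r^2,0)$ and $\bar a_i=a_{z_i}(t_1)$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
$$\Omega_i(s,y)=\chi(|y|/M)^4(1+4\bar a_is)^{-d/2}e^{-|y|^2/(1+4\bar a_is)} .$$
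For $t\in[t_2,t_1]$, let $\omega_x(t)=\Omega_i((t_1-t)/r^2,(x-z_i)/r)$ on $B(z_i,Mr)$, and let $\omega=0$ off $U$. Without the cut-off, $\Omega_i$ solves the heat equation with diffusivity $\bar a_i$. Also $a_x(t)=\bar a_i+o(1)$ on $B(z_i,Mr)\times[t_2,t_1]$. Hence
$$|\dot\omega_x+a_x\Delta\omega_x|\le r^{-2}\big(Ce^{-cM^{\gamma/d}}+o(1)\big),\tag{3.9}$$
where $c$ and $C$ do not depend on $M$. Put $|\nabla\omega|_x^2=\sum_{b\ni x}|\nabla_b\omega|^2$. Because of the fourth power of $\chi$,
$$|\Delta\omega_x|+|\nabla\omega|_x^2\le C_Mr^{-2}(\sqrt{\omega_x}+r^{-1}).\tag{3.10}$$

**The weighted entropy.** Order $U$ by decreasing $\omega(t)$. Break ties by increasing distance to the centre of the ball, and then in a fixed way. Put
$$\mathcal H(t)=\sum_{x\in U}\omega_xh_x=\int_0^1H_{\{\omega>s\}}\,ds .$$
This function is continuous. At each time it equals one of the finitely many absolutely continuous functions obtained by freezing the order. It is therefore absolutely continuous, and for almost every $t$ we may differentiate it with the order frozen.

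Let $\varepsilon=(A_N\log N)^{-2}$, $\Lambda=\{\omega>\varepsilon\}$ and $\mathcal R=\{\omega\ge3\varepsilon\}$. Lemma 3.3 applies with $n=l$. Indeed $\omega$ is $C_M/r$-Lipschitz, and $\mathcal C_x$ can be placed on the side of $x$ facing away from the centre. By (3.2) and (3.4), the levels $s<\varepsilon$ produce a dissipation of at least $\varepsilon\mathcal D/2$.

Consider neighbours $x,y$ with $\omega_x>\omega_y$. Their bond crosses the boundary of $\Lambda'=\{\omega>s\}$ exactly when $\omega_y\le s<\omega_x$, and then $\Lambda_x\subset\Lambda'\subset\Lambda_y^-$. By (3.2),
$$\|u_y^{\Lambda'}\|^2\le q_y,\qquad \|u_x^{\Lambda'}\|^2\ge q_x .$$
After integration in $s$, the first terms of (3.5) thus add up to at most
$$\tfrac12\sum_{x\sim y,\ \omega_x>\omega_y}(\omega_x-\omega_y)(q_y-q_x)=\tfrac12\sum_xq_x\Delta\omega_x .$$
We apply Young's inequality to the second terms of (3.5), and Lemma 3.2(a) to the last sum in (3.3). For $0<\delta<1$ we obtain
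$$\dot{\mathcal H}\le\sum_x\big(\dot\omega_xh_x+\tfrac12q_x\Delta\omega_x+\delta|\nabla\omega|_x^2q_x\big)-\frac\varepsilon2\mathcal D+\frac2\delta\sum_{b\subset U}\|\xi_b\|^2+CN^{-2}(|U|+H_U).$$

We now replace $q_x$ by $2a_xh_x$. On $\mathcal R$ we use (3.7). Off $\mathcal R$ we use (3.10), the bound $q_x\le CA_Nh_x$, and $A_N\sqrt\varepsilon\to0$. The total error is at most
$$o(1)r^{-2}H_U+C_Mr^{-2}l^{d+2}\mathcal D,$$
and the second term is absorbed by the dissipation. With (3.9) this gives
$$\dot{\mathcal H}\le r^{-2}\big(Ce^{-cM^{\gamma/d}}+C_M\delta+o(1)\big)\Phi(Mr)+C_{M,\delta}\Big(\sum_b\|\beta_b\|^2+r^dN^{-2}\Big).$$

**Integration in time.** We have $\omega(t_1)\ge e^{-4}$ on $S_r$, so $\mathcal H(t_1)\ge e^{-4}H_{S_r}(t_1)$. If $t_2=0$, then $\mathcal H(t_2)\le\mathfrak h$. Otherwise
$$\mathcal H(t_2)\le C\Theta^{-d/2}\Phi(Mr)=CM^{-d+\gamma/2}\Phi(Mr),$$
with $C$ independent of $M$. We integrate over $[t_2,t_1]$ and use (3.1). The result follows by choosing $M$ large, then $\delta$ small, and then $N$ large. ∎

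### 3.5 Proof of Theorem 3.1

Put $r_j=M^jN^{c_0}$, and let $J$ be the last index with $r_J\le N^{1-\gamma}$. The hypothesis of Proposition 3.5 fails for at most $2k^2$ indices $j$. For those we use $\Phi(r_j)\le\Phi(r_{j+1})$, which costs a constant factor in total. Note that $M^{-j(d-\gamma)}\le N^{2\gamma}r_j^{-d}$. Iterating, and using Proposition 3.4 at scale $r_J$, we get
$$\Phi(r_0)\le C\mathfrak h+CN^{2\gamma}\Big(\sum_{j<J}r_j^2N^{-2}+r_J^{-d}N^{d-\alpha}\Big)\le C(1+\mathfrak h).$$

Take $\mathcal B=\{\phi(t_0)\in\mathcal A,\ \sigma>t_0\}$. Under $\mathbb Q$ the law of $\phi_S(t_0)$ is carried by $\mathcal A$, so $\Phi(r_0)\ge-\log\nu_{t_0}(\mathcal A)$. Hence
$$\mathbb P(\phi(t_0)\in\mathcal A,\ \sigma>t_0)\le e\,\nu_{t_0}(\mathcal A)^{1/C}.\tag{3.11}$$

It remains to remove the stopping time. By Bernstein's inequality and the Gaussian tails of $\pi_\lambda$, a given spin or cube average exceeds half of its threshold with negligible $\nu_t$-probability. In particular $\mathbb P(\sigma=0)$ is negligible. Suppose that $0<\sigma\le TN^2$, and let $t_0$ be the last multiple of $N^{-n_0}$ strictly before $\sigma$. By Lemma 2.3, outside a negligible event, some spin or cube average exceeds half of its threshold at time $t_0$. Thus (3.11) with $k=1$ and a union bound over polynomially many events show that $\mathbb P(\sigma\le TN^2)$ is negligible.

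Finally, the density of the marginal of $\nu_t$ with respect to $\nu$ has squared $L^2(\nu)$ norm at most $e^{C|S|/N}\le C$. So $\nu_t(\mathcal A)\le C\nu(\mathcal A)^{1/2}$, and the theorem follows. ∎

**Corollary 3.6.** *Factors and $W$-factors of scale $1\le\ell\le N^{c_0}$ are bounded in every $L^q(\mathbb P)$, uniformly in $N$ and $t\le TN^2$.*

*Proof.* Under $\nu_t$ such a variable $F$ is a normalized sum of independent centred variables, so all its moments are bounded. Theorem 3.1 gives $\mathbb P(|F|>y)\le C_ny^{-n}+\epsilon_N$ for every $n$. Lemma 2.3 controls the values of $y$ above a fixed power of $N$. ∎

## 4 Expansion of the Equilibrium Semigroup

In this section $\Lambda=S_r$ is a union of at most $k$ balls, and $\ell^5\le r\le N^{c_0}$. We denote by $P_t$ the semigroup of the closed dynamics in $\Lambda$. The measure $\nu$ is one of its reversible product measures, with parameters in a fixed compact interval. The variables $\bar\phi,\psi,W$ are formed with the parameters of $\nu$, and $\|\cdot\|$ is the norm of $L^2(\nu)$.

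We write $E_L$ for the conditional expectation given the spins in $S_L\cap\Lambda$. Let $\mathcal M_n(L)$ be the symmetric convex hull of the monomials of scale $L$ and degree at most $n$ whose centres are among the $z_i$. The constant $1$ counts as a monomial of degree $0$.

**Theorem 4.1.** *Fix $k$ and $A>0$. There are $n$ and $C$ such that, for every large $\ell$, there is a finite family $(s_\beta,j_\beta,c_\beta)$, depending only on $k,A,\ell$, with*
$$0\le s_\beta\le3\ell^4,\qquad j_\beta\in\mathbb N,\quad 2^{j_\beta}\le C\ell,\qquad c_\beta\ge0,\quad\sum_\beta c_\beta2^{Aj_\beta}\le C\ell^{-1/8},$$
*and with the following property. Let $G$ be $\mathcal F_{S_\ell}$-measurable, and within distance $\ell^{-1/4}$ in $L^2(\nu)$ of a defect of scale $\ell$ and degree at most $k$, with centres among the $z_i$. Then there are $\Pi_\beta\in\mathcal M_n(2^{j_\beta}\ell)$, depending linearly on $G$, such that*
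$$\Big\|P_\tau G-\sum_\beta c_\beta P_{\tau-s_\beta}\Pi_\beta\Big\|\le C\ell^{-A}\qquad\text{for all }\tau\ge3\ell^4 .$$

The exponent $1/8$ does not depend on $k$ or $A$, and this will be essential in Section 5.

### 4.1 A cut-off estimate

**Lemma 4.2.** *If $F$ is $\mathcal F_{S_L}$-measurable, $t\ge1$ and $R\ge L$, then*
$$\|(1-E_R)P_tF\|\le Ce^{-(R-L)/\sqrt t}\|F\|.$$

*Proof.* We follow [13]. Put $F_s=P_sF$, $Q_j=1-E_{L+j}$, $\delta_j=Q_j-Q_{j+1}$ and $\alpha_j=e^{2j/\sqrt t}$. Consider
$$\Psi(s)=\|F_s\|^2+\sum_{j\ge0}(\alpha_{j+1}-\alpha_j)\|Q_jF_s\|^2=\|E_LF_s\|^2+\sum_{j\ge0}\alpha_{j+1}\|\delta_jF_s\|^2 .$$
If $b$ is contained in $S_{L+j}$, then $D_b$ commutes with $Q_j$. If $b$ is disjoint from $S_{L+j}$, then $D_bQ_j=D_b$. If $b$ leaves $S_{L+j}$ and its outer end is $y$, integration by parts in $\phi_y$ gives
$$D_bQ_jF_s=Q_jD_bF_s\pm E_{L+j}[\psi_y\delta_jF_s].$$
By Bessel's inequality, the squared norms of these last terms add up to at most $C\|\delta_jF_s\|^2$.

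Let $d_j^2$ be the sum of $\|D_bF_s\|^2$ over the bonds leaving $S_{L+j}$. These bonds are disjoint from $S_{L+i}$ for $i<j$. Hence
$$\Psi'\le\sum_j\big(-2\alpha_jd_j^2+C(\alpha_{j+1}-\alpha_j)d_j\|\delta_jF_s\|\big)\le\frac Ct\Psi .$$
So $\Psi(t)\le e^C\|F\|^2$, which gives the result. ∎

### 4.2 Approximation of functions of small energy

**Lemma 4.3.** *Fix an integer $M\ge2d$. Let $\ell\le L\le\ell^2$ and $1\le m\le L$ be integers, with $\ell$ large. Suppose that $\|U\|\le1$ and $\mathcal E(U)\le L^{-2}$. Let $S$ be the union of the cells of size $m$ that meet $S_{ML}$, and put $F=\nu(U|\mathcal F_S)$. Then the following hold.*

(i) $\|F-F_{\le n}\|^2\le C_M/n$.

(ii) *There are functions $\bar c_j$ on $S^j$, constant on products of cells and with $\ell^2$ norm at most $C_n$, such that*
$$\Pi=\sum_{j\le n}\ \sum_{x_1,\dots,x_j\text{ distinct}}\bar c_j(x_1,\dots,x_j)\,\bar\phi_{x_1}\cdots\bar\phi_{x_j}$$
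*satisfies $\|F_{\le n}-\Pi\|^2\le C_{M,n}(m^2L^{-2}+m^{-d})$.*

(iii) *For every $\epsilon>0$ there are $n$ and $C$ such that, for large $\ell$ and a suitable $m$, the function $F$ is within $\epsilon$ of an element of $C\mathcal M_n(2ML)$.*

*The approximations in* (ii) *and* (iii) *are linear in $U$.*

*Proof.* By density we may assume that $U$ is smooth. Put $v_x=\nu(\partial_xU|\mathcal F_S)$, so that $\sum_b\|\nabla_bv\|^2\le L^{-2}$. For $x\in S$ we have $v_x=\partial_xF$. For $x\notin S$ we have $v_x=\nu(\psi_xU|\mathcal F_S)$, so Bessel's inequality gives $\sum_{x\notin S}\|v_x\|^2\le C$.

Since $S\subset S_{2ML}$, for each $x\in S$ one of the points $x+5iMLe_1$, $1\le i\le k$, lies outside $S$. The segment joining $x$ to that point lies in $\Lambda$. Cauchy–Schwarz along these segments gives
$$\sum_{x\in S}\|v_x\|^2\le C_M .$$
Now (i) follows from (2.1) and the one-site Poincaré inequality.

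We turn to (ii). Let $K(x)$ be the cell of $x$, and $\bar v_K$ the average of $v$ over a cell $K\subset S$. The discrete Poincaré inequality and Jensen's inequality give
$$\sum_{x\in S}\|v_x-\bar v_{K(x)}\|^2\le Cm^2L^{-2},\qquad\sum_K\|\bar v_K\|^2\le C_Mm^{-d}.\tag{4.1}$$
Define $\mathsf M_xf=\mathsf E_xf+\mathsf E_x[\psi_xf]\,\bar\phi_x$. These operators are bounded, commute, and preserve each space of the orthogonal decomposition. Since $\mathsf E_x[\psi_xf]=\mathsf E_x\partial_xf$, the Poincaré inequality gives
$$\|(1-\mathsf M_x)f\|\le C\|(1-\mathsf E_x)\partial_xf\| .$$
Moreover $\prod_{x\in X}\mathsf M_xF_X=c(X)\prod_{x\in X}\bar\phi_x$, where $c(X)=\nu(F\prod_{x\in X}\psi_x)$. Telescoping this product, we get
$$\Big\|F_{\le n}-\sum_{|X|\le n}c(X)\prod_{x\in X}\bar\phi_x\Big\|^2\le C_n\sum_{x\in S}\|(1-\mathsf E_x)(v_x)_{\le n}\|^2\le C_{M,n}(m^2L^{-2}+m^{-d}).$$
In the last step we replaced $v_x$ by $\bar v_{K(x)}$, and used (4.1) and (2.1).

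View $c$ as a symmetric function $c_j$ on $S^j$ which vanishes on the diagonals. Its $\ell^2$ norm is at most $C_n$. At distinct sites it equals $\nu(v_{x_1}\psi_{x_2}\cdots\psi_{x_j})$. We compare it with
$$\nu(\bar v_{K(x_1)}\psi_{x_2}\cdots\psi_{x_j})\,1_{\{x_2,\dots,x_j\text{ distinct}\}},$$
which is constant on cells in the variable $x_1$. By Bessel's inequality and (4.1), the squared $\ell^2$ distance is at most $C_nm^2L^{-2}$ off the diagonals. On the set $x_1\in\{x_2,\dots,x_j\}$ it is at most $C_n\sum_K\|\bar v_K\|^2$. By symmetry the same holds in each variable. The cell averages in different variables are commuting orthogonal projections. So (ii) holds with $\bar c_j$ equal to the average of $c_j/j!$ over products of cells.

For (iii), first choose $n$ by (i). Then take $m=\lfloor\vartheta L\rfloor$, with $\vartheta$ small, in (ii). Divide each cell into $q$ parts of nearly equal cardinality, and delete from $\Pi$ the tuples having two sites in the same part. This changes $\Pi$ by at most $C_nq^{-1/2}$, and we fix $q$ large. What remains is a combination of boundedly many products of sums of $\bar\phi$ over distinct parts. The coefficient of a product of $j$ sums is $O(L^{-jd/2})$, and each part lies in some ball $B(z_i,2ML)$. This proves (iii). ∎

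**Lemma 4.4.** *A defect $G$ of scale $\ell$ and degree at most $k$, with centres among the $z_i$, satisfies $\|G\|\le C$ and $\|P_{\ell^2}G\|\le C\ell^{-1/4}$.*

*Proof.* The first bound follows from Hölder's inequality. Let $j$ be the degree of $G$. We first project $G$ orthogonally on the multilinear polynomials in $\bar\phi$. Expand $G$ into terms $W_{x_1}\bar\phi_{x_2}\cdots\bar\phi_{x_j}$, and group the indices into blocks of equal sites. Each block is projected on the span of $1$ and $\bar\phi_x$.

The terms in which $i$ blocks give a linear function and $i'$ blocks give a constant have total norm $O(\ell^{d(i+2i'-j)/2})$. A block giving a constant has at least two indices. Since $W_x$ is orthogonal to $1$ and $\bar\phi_x$, the block containing $W$ needs two indices to give a linear function, and three to give a constant. Hence $i+2i'\le j-1$, and the projection has norm $O(\ell^{-d/2})$.

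Now let $\|U_0\|\le1$ and $U=P_{\ell^2}U_0$. The spectral theorem gives $\mathcal E(U)\le\ell^{-2}$. Apply Lemma 4.3(ii) with $L=\ell$, $n=k$ and $m=\lfloor\sqrt\ell\rfloor$. As $G=G_{\le k}$ is $\mathcal F_S$-measurable,
$$|\nu(U_0P_{\ell^2}G)|=|\nu(GF_{\le k})|\le|\nu(G\Pi)|+C\ell^{-1/4}\le C\ell^{-1/4}.\qquad∎$$

### 4.3 Proof of Theorem 4.1

Let $F$ be $\mathcal F_{S_L}$-measurable, with $\|F\|\le1$ and $\ell\le L\le\ell^2$. Apply Lemma 4.3(iii) to $U=P_{L^2}F$ with $M=2^{j_0}$, and let $\Pi\in C\mathcal M_n(2ML)$ be the resulting approximation. Then
$$P_{L^2}F=\Pi+\sum_{j>j_0}F_j,\tag{4.2}$$
where $F_{j_0+1}=E_{2ML}U-\Pi$, and $F_j=(E_{2^jL}-E_{2^{j-1}L})U$ for larger $j$. Each $F_j$ depends only on the spins in $S_{2^jL}$.

By Lemma 4.2, $\|F_j\|\le\epsilon_j$, where $\epsilon_{j_0+1}=\epsilon+Ce^{-M}$ and $\epsilon_j=Ce^{-2^{j-1}}$ for larger $j$. Here $C$ is independent of $M$. We choose first $j_0$ and then $\epsilon$ so that
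$$\sum_{j>j_0}2^{Aj}\epsilon_j\le\tfrac12 .$$

Next decompose $P_{\ell^2}G=\sum_{j\ge0}G_j$ along the projections $E_{2^j\ell}$. By Lemmas 4.2 and 4.4,
$$\|G_j\|\le C\min(\ell^{-1/4},e^{-2^{j-1}})\le C\ell^{-1/8}e^{-2^{j-2}} .$$
We call these terms the remainders of generation $0$. Apply (4.2), suitably normalized, to every remainder whose scale is at most $\ell^2$, and repeat. Each remainder has a scale $2^j\ell$ and a norm bound $w$ which do not depend on $G$. In generation $g$ we have
$$\sum2^{Aj}w\le C2^{-g}\ell^{-1/8}.$$

The scale at least doubles at each step. So the procedure stops, and the time used along any branch is at most $3\ell^4$. A remainder which is expanded produces an element of $Cw\,\mathcal M_n(2^{j+j_0+1}\ell)$; these are the $c_\beta\Pi_\beta$. A remainder which is not expanded has $2^j>\ell$, so the norms of all these add up to at most $C\ell^{-A}$. Since $P_t$ is a contraction, the theorem follows. ∎

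## 5 The Boltzmann–Gibbs Principle

We return to the process (1.1). Factors at time $t$ are formed with the parameters of $\nu_t$ and evaluated at $\phi(t)$.

**Theorem 5.1.** *Let $\kappa=c_0/45$. For every bounded measurable deterministic function $g$,*
$$\mathrm{Var}\Big(\int_0^{TN^2}\sum_xg_x(t)W_x(t)\,dt\Big)\le CN^{d+2-\kappa}\int_0^{TN^2}\max_xg_x(t)^2\,dt .$$

The proof alternates two steps. Itô's formula turns monomials into defects, at a logarithmic cost. Theorem 4.1 turns defects into monomials, with a polynomial gain.

Put $\ell_0=\lfloor N^{c_0/10}\rfloor$, $\tau=\ell_0^9$ and $r=\ell_0^{10}$. A *source* is a random variable
$$X=\int_0^{TN^2}\!\!\int G(\phi(t))\,\mu_t(dG)\,dt ,$$
where $(\mu_t)$ is a deterministic measurable family of finite positive measures. They are carried either by monomials or by defects, of a fixed scale $\ell$ and of degree between $1$ and $k$. Signs can be put in the coefficients of the factors. We set
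$$\mathfrak w(t)=\max_z\mu_t\{G:\ z\text{ is a centre of }G\},\qquad[X]=\|\mathfrak w\|_{L^2(dt)} .$$
Let $\mathsf M_k(\ell)$ and $\mathsf D_k(\ell)$ be the best constants $C$ in
$$\mathrm{Var}(X)^{1/2}\le CN^{d/2+1}\ell^{d/2}[X],$$
for sources of monomials and of defects respectively. The total mass of $\mu_t\,dt$ is at most $CN^{d+1}[X]$. So Corollary 3.6 gives
$$\mathsf M_k(\ell)+\mathsf D_k(\ell)\le C_kN^{d/2}\qquad(\ell\le r).\tag{5.1}$$

### 5.1 From monomials to defects

**Proposition 5.2.** *For $1\le\ell\le r$ we have $\mathsf M_k(\ell)\le(\log N)^{C_k}(1+\mathsf D_k(\ell))$.*

*Proof.* In this proof $\lesssim$ hides a power of $\log N$. Let $G=\prod_i\langle h^i(t),\bar\phi(t)\rangle$ be a monomial with centres $z_i$. Extend each $h^i$ to $s\le t$ by solving $\partial_sh+a\Delta h=0$. Put $u=t-s$. With the kernel $\Gamma$ of the Appendix, Lemma 7.1 gives
$$|h^i|+(1+u)^{1/2}|\nabla h^i|+(1+u)|\Delta h^i|\lesssim\ell^{d/2}\,\Gamma_{u+\ell^2}(\cdot-z_i).\tag{5.2}$$
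Suppose that $|h|\le\ell^{d/2}\Gamma_{u+\ell^2}(\cdot-z_i)$. Writing $h=|B(0,\ell)|^{-1}\sum_z1_{B(z,\ell)}h$, we obtain
$$\langle h,\bar\phi\rangle=C\sum_z\Gamma_{u+\ell^2}(z-z_i)F_z,\tag{5.3}$$
where $F_z$ is a factor of scale $\ell$ and centre $z$. The same holds with $W$ in place of $\bar\phi$. In particular $Z_i(s)=\langle h^i(s),\bar\phi(s)\rangle$ satisfies $\|Z_i(s)\|_{L^q}\lesssim1$ for each $q$.

Let $Z^{(i)}$ be the product of the $Z$'s with $Z_i$ omitted, and define $Z^{(ij)}$ likewise. By (1.2) and Itô's formula,
$$\begin{aligned}G={}&\prod_iZ_i(0)+\sqrt2\sum_i\int_0^tZ^{(i)}\langle\nabla h^i,d\mathsf B\rangle+\sum_i\int_0^tZ^{(i)}\langle\Delta h^i,W\rangle\,ds\\&+\int_0^t\Big(\sum_iZ^{(i)}\langle h^i,\mathsf r\rangle+2\sum_{i<j}Z^{(ij)}\langle\nabla h^i,\nabla h^j\rangle\Big)ds .\end{aligned}$$
We integrate this against $\mu_t(dG)\,dt$, and use repeatedly that
$$\int\Gamma_{u+\ell^2}(x-z_i(G))\,\mu_t(dG)\le C\mathfrak w(t).$$

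*The initial term.* Its derivative in $\phi_x(0)$ has $L^2$ norm $\lesssim\ell^{d/2}\int\mathfrak w\lesssim\ell^{d/2}N[X]$. By the Poincaré inequality for $\nu_0$, its standard deviation is $\lesssim N^{d/2+1}\ell^{d/2}[X]$.

*The martingale term.* The integrand of $d\mathsf B_b(s)$ has $L^2$ norm
$$\lesssim\ell^{d/2}\int_s^{TN^2}\mathfrak w(t)(1+t-s)^{-1/2}dt .$$
Itô's isometry and Young's convolution inequality give the same bound on the standard deviation.

*The other terms.* By (5.2), $|\langle h^i,\mathsf r\rangle|+|\langle\nabla h^i,\nabla h^j\rangle|\lesssim(1+u)^{-1}$. We expand each remaining $Z_j$, and $\langle\Delta h^i,W\rangle$, by (5.3). We obtain a constant, a source of defects of degree at most $k$, and a source of monomials of degree at most $k-1$. Both sources have scale $\ell$, and their functions $\mathfrak w'$ satisfy
$$\mathfrak w'(s)\lesssim\int_s^{TN^2}\mathfrak w(t)(1+t-s)^{-1}dt .$$
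By Young's inequality, their norms $[\,\cdot\,]$ are $\lesssim[X]$.

Thus $\mathsf M_k\lesssim1+\mathsf D_k+\mathsf M_{k-1}$, with $\mathsf M_0=0$. Induction on $k$ finishes the proof. ∎

### 5.2 From defects to monomials

**Proposition 5.3.** *For every $k$ and $A$ there are $n$ and $C$ such that, for integers $\ell_0\le\ell\le\ell_0^2$,*
$$\mathsf D_k(\ell)\le C\ell^{-1/8}\max_{j\ge0:\ 2^j\le C\ell}2^{-Aj}\mathsf M_n(2^j\ell)+CN^{-1/2}.$$

*Proof.* Let $G$ be a defect at a time $t\ge\tau$, and let $\Lambda=S_r$ be built on its centres. On each component of $\Lambda$, freeze $\lambda_x(t)$ at its value at one point. This defines a reversible measure $\nu$ for the closed dynamics. Its parameters are within $Cr/N$ of $\lambda_x(s)$, for $x\in\Lambda$ and $|s-t|\le2\tau$.

In $L^2(\nu)$, the function $G$ is within $C\ell^{d/2}r/N\le\ell^{-1/4}$ of the corresponding frozen defect. We apply Theorem 4.1 with an exponent $A'\ge A+d/2$, to be chosen, and put
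$$\Xi_{G,t}=G(\phi(t))-\sum_\beta c_\beta\Pi_\beta(\phi(t-s_\beta)).$$

**The monomials.** A frozen factor in $\Pi_\beta$ differs from a factor at time $t-s_\beta$ by a constant of modulus at most $1$. So, for each $\beta$, integrating $c_\beta\Pi_\beta$ against $\mu_t\,dt$ over $t\ge\tau$ gives a constant plus a source of monomials. This source has scale $2^{j_\beta}\ell$ and degree at most $n$. Its centres are among the original ones, and $s_\beta$ and $c_\beta$ do not depend on $(G,t)$. Its norm $[\,\cdot\,]$ is therefore at most $Cc_\beta[X]$. Summing over $\beta$ gives the first term of the proposition.

**The conditional mean of $\Xi$.** Corollary 3.6 shows that $\Xi_{G,t}$ is bounded in $L^4$. By Lemma 7.2 we may replace $\phi$ by the closed dynamics started at time $t-\tau$. Up to an error which is negligible in $L^4$,
$$\mathbb E[\Xi_{G,t}|\mathcal G_{t-\tau}]=R(\phi(t-\tau)),\qquad R=P_\tau G-\sum_\beta c_\beta P_{\tau-s_\beta}\Pi_\beta .$$
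In particular $R(\phi(t-\tau))$ is bounded in $L^4$. Since $\|R\|_{L^2(\nu)}\le C\ell^{-A'}$, Theorem 3.1 gives
$$\mathbb P\big(|R(\phi(t-\tau))|>\ell^{-A'/2}\big)\le C\ell^{-\theta A'}+\epsilon_N .$$
Here $\theta$ does not depend on $A'$. By Hölder's inequality, we can thus choose $A'$ so that
$$\big\|\mathbb E[\Xi_{G,t}|\mathcal G_{t-\tau}]\big\|_{L^2}\le CN^{-d-1}.\tag{5.4}$$

**The correlations of $\Xi$.** Consider $\Xi=\Xi_{G,t}$ and $\Xi'=\Xi_{G',t'}$ with $t'\le t$. If $t-t'>\tau$, then (5.4) gives $|\mathbb E\,\Xi\Xi'|\le CN^{-d-1}$.

Suppose instead that $t-t'\le\tau$, and that every centre of $G$ is at distance more than $2r$ from every centre of $G'$. Start the two closed dynamics at time $t'-\tau$. They are conditionally independent given $\mathcal G_{t'-\tau}$. So Lemma 7.2 and (5.4) give the same bound.

For the remaining pairs we use $|\mathbb E\,\Xi\Xi'|\le C$. Their total mass is at most
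$$C\iint_{|t-t'|\le\tau}N^d\mathfrak w(t)\,r^d\mathfrak w(t')\,dt\,dt'\le CN^dr^d\tau[X]^2\le CN^{d+1}[X]^2 .$$
The total mass of all pairs is at most $CN^{2d+2}[X]^2$. Hence the integral of $\Xi$ against $\mu_t\,dt$ has second moment at most $CN^{d+1}[X]^2$.

**The times $t<\tau$.** Here we take $\Xi_{G,t}=G(\phi(t))-\mathbb EG(\phi(t))$, and start the closed dynamics at time $0$. Since $\nu_0$ is a product measure, closed dynamics in disjoint sets are independent. The same count again gives the bound $CN^{d+1}[X]^2$.

These last two contributions give the term $CN^{-1/2}$. ∎

### 5.3 Proof of Theorem 5.1

Choose $A$, depending only on $d$, such that $\ell_0^A\ge N^d$. Put
$$\mathsf D_k^*=\max_{j\ge0:\ 2^j\le\ell_0}2^{-Aj}\mathsf D_k(2^j\ell_0).$$
We combine Propositions 5.3 and 5.2. A scale larger than $\ell_0^2$ carries a weight of at most $\ell_0^{-A}$, and for such scales we use (5.1). For every $k$ there is thus an $n$ such that
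$$\mathsf D_k^*\le(\log N)^C\ell_0^{-1/8}\big(1+\mathsf D_n^*+\ell_0^{-A}N^{d/2}\big)+CN^{-1/2}\le C\ell_0^{-1/9}(1+\mathsf D_n^*).$$
Starting from $k=1$, we iterate this a fixed number $J$ of times, where $\ell_0^{(J-1)/9}\ge N^{d/2}$. The degrees which occur do not depend on $N$. Bounding the last term by (5.1), we get
$$\mathsf D_1(\ell_0)\le C\ell_0^{-1/9}\le CN^{-\kappa/2}.$$
Finally, write $g=|B(0,\ell_0)|^{-1}\sum_z1_{B(z,\ell_0)}g$. The variable in the theorem is then a source of defects of degree $1$ and scale $\ell_0$, with $\ell_0^{d/2}\mathfrak w(t)\le C\max_x|g_x(t)|$. ∎

## 6 Central Limit Theorem

We can now state our main result. Here $t\in[0,T]$ is macroscopic time, and $H^{-s}=H^{-s}(\mathbb T^d)$.

**Theorem 6.1.** *Let $d\ge1$ and $s>d/2+4$. Under* (H0)*, the sequence $Y^N$ converges in law in $C([0,T],H^{-s})$ to the unique process $Y$ such that, for all $f\in C^\infty(\mathbb T^d)$,*
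$$Y_t(f)=Y_0(f)+\int_0^tY_u\big(a(\rho(u,\cdot))\Delta f\big)\,du+M_t(f).\tag{6.1}$$
*Here $Y_0$ is a centred Gaussian field with $\mathbb EY_0(f)^2=\int f^2/a(\rho_0)$. The process $M$ is a centred continuous Gaussian martingale, independent of $Y_0$, with $\langle M(f)\rangle_t=2t\int|\nabla f|^2$.*

### 6.1 Evolution equation of $Y^N$

Put $\Delta_Nf(y)=N^2\sum_i\big(f(y+e_i/N)+f(y-e_i/N)-2f(y)\big)$. Subtracting expectations in (1.2), we get
$$Y^N_t(f)=Y_0^N(f)+\int_0^tY_u^N\big(a(\rho(u,\cdot))\Delta_Nf\big)du+R_t^N(f)+M_t^N(f),\tag{6.2}$$
where
$$R^N_t(f)=N^{-d/2}\int_0^t\sum_x\Delta_Nf(x/N)\,(W_x-\mathbb EW_x)(N^2u)\,du,$$
$$M^N_t(f)=\sqrt2\,N^{-d/2}\langle\nabla f(\cdot/N),\mathsf B(N^2t)\rangle .$$

**Lemma 6.2.** *We have*
$$\mathbb E\sup_{t\le T}R_t^N(f)^2\le CN^{-\kappa/2}\|f\|_{C^2}^2,\qquad\sup_{t\le T}\mathbb EY_t^N(f)^2\le C\|f\|_{C^2}^2 .$$

*Proof.* By Theorem 5.1, the increment of $R^N(f)$ over an interval $I$ has second moment at most $CN^{-\kappa}|I|\,\|f\|_{C^2}^2$. Divide $[0,T]$ dyadically, down to a mesh of order $N^{-d-1}$. The value at a grid point is a sum of at most one increment from each of $O(\log N)$ levels. So the maximum over the grid has second moment at most $CN^{-\kappa}(\log N)^2\|f\|_{C^2}^2$.

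By Corollary 3.6, $\mathbb E|\partial_tR_t^N(f)|^2\le CN^d\|f\|_{C^2}^2$. By Cauchy–Schwarz, the largest oscillation between grid points has second moment at most $CN^{-1}\|f\|^2_{C^2}$. This proves the first bound.

For the second, let $h$ solve $\partial_uh+a\Delta h=0$ in microscopic time, with $h(N^2t)=f(\cdot/N)$. The function $w=a\Delta h$ solves $\partial_uw+a\Delta w=(\dot a/a)w$, and $\dot a=O(N^{-2})$. The maximum principle gives
$$|h|\le\|f\|_\infty,\qquad|\Delta h|\le CN^{-2}\|f\|_{C^2},$$
and hence $\sum_b|\nabla_bh|^2=-\langle h,\Delta h\rangle\le CN^{d-2}\|f\|_{C^2}^2$. The mild form of (1.2) is
$$N^{d/2}Y^N_t(f)=\langle h(0),\bar\phi(0)\rangle+\int_0^{N^2t}\langle\Delta h,W-\mathbb EW\rangle\,du+\sqrt2\int_0^{N^2t}\langle\nabla h,d\mathsf B\rangle .$$
Each term has variance at most $CN^d\|f\|_{C^2}^2$, by independence, Theorem 5.1 and Itô's isometry respectively. ∎

### 6.2 Proof of Theorem 6.1

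We begin with tightness. Choose $s'$ with $d/2+4<s'<s$. The Fourier basis $(f_m)$ satisfies
$$\sum_m(1+|m|)^{-2s'}\|f_m\|_{C^4}^2<\infty .$$
Summing the bounds of Lemma 6.2 over this basis, we find the following for the four terms of (6.2).

- $Y_0^N$ is bounded in mean square in $H^{-s'}$.
- The integral term is bounded in mean square in $H^1([0,T],H^{-s'})$.
- $R^N$ tends to $0$ in mean square in $C([0,T],H^{-s'})$.
- $M^N$ is Gaussian, and $\mathbb E\|M_t^N-M^N_u\|_{H^{-s'}}^4\le C|t-u|^2$.

The embedding $H^{-s'}\subset H^{-s}$ is compact. So Kolmogorov's criterion and the Arzelà–Ascoli theorem show that $(Y^N,M^N)$ is tight in $C([0,T],H^{-s})^2$.

We now identify the limit. The variables $Y_0^N$ and $M^N$ are independent. The first converges to $Y_0$ by Lindeberg's theorem. The second is Gaussian, and its covariance converges to that of $M$. For smooth $f$ we have $\|\Delta_Nf-\Delta f\|_{C^2}\to0$, so Lemma 6.2 allows us to replace $\Delta_N$ by $\Delta$ in (6.2). Hence every limit point satisfies (6.1).

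Let $f_u$ be the smooth solution of $\partial_uf_u+a(\rho)\Delta f_u=0$ with $f_t=f$. Testing (6.1) against $f_u$ gives
$$Y_t(f)=Y_0(f_0)+\int_0^tdM_u(f_u).$$
This determines $Y$ in terms of $(Y_0,M)$, and shows that it is Gaussian. The whole sequence therefore converges. ∎

## 7 Appendix

Put $\Gamma_u(x)=(1+u)^{-d/2}(1+|x|/\sqrt{1+u})^{-d-1}$ for $x\in\mathbb T_N$ and $0\le u\le CN^2$. Then $\sum_x\Gamma_u(x)\le C$ and $\Gamma_u*\Gamma_v\le C\Gamma_{u+v}$. Also $\Gamma_{u+\ell^2}$ varies by a bounded factor on each ball of radius $\ell$.

**Lemma 7.1.** *Let $h$ solve $\partial_sh+a\Delta h=0$ for $0\le s\le t\le TN^2$, with $h(t)=1_{\{y\}}$. With $u=t-s$,*
$$|h|+(1+u)^{1/2}|\nabla h|+(1+u)|\Delta h|\le C\log N\ \Gamma_u(\cdot-y).$$

*Proof.* We use Levi's parametrix. Let $p_u$ be the kernel of $e^{u\Delta}$. Its Fourier representation gives, for every $n$ and for $j\le2$,
$$|\nabla^jp_u(x)|\le C_n(1+u)^{-(d+j)/2}(1+|x|/\sqrt{1+u})^{-n}.$$
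Put $Z(s,x;t,y)=p_{a_y(t)u}(x-y)$, and
$$K=(\partial_s+a_x(s)\Delta)Z=(a_x(s)-a_y(t))\Delta Z .$$
Since $|a_x(s)-a_y(t)|\le C(|x-y|/N+u/N^2)$, we have $|K|\le CN^{-1}u^{-1/2}\Gamma_u$.

Let $\circ$ denote the space-time composition of kernels. By induction,
$$|K^{\circ n}|\le C^nN^{-n}u^{n/2-1}(n!)^{-1/2}\Gamma_u .$$
So $\mathsf K=\sum_{n\ge1}K^{\circ n}$ converges, and $|\mathsf K|\le CN^{-1}u^{-1/2}\Gamma_u$. We have $h=Z+Z\circ\mathsf K$. For $j\le2$,
$$|\nabla^j(Z\circ\mathsf K)|\le CN^{-1}\Gamma_u\int_0^u(1+v)^{-j/2}(u-v)^{-1/2}dv\le C\log N\,(1+u)^{-j/2}\Gamma_u .\qquad∎$$

**Lemma 7.2.** *Let $r$ and $\tau$ be as in Section 5, and let $\Lambda=S_r$ be a union of at most $k$ balls. Let $\phi'$ be the closed dynamics in $\Lambda$, started at time $t_*$ from $\phi_\Lambda(t_*)$ and driven by the same Brownian motions. Then $\phi_x(t)-\phi'_x(t)$ is negligible in every $L^q$, uniformly for $x\in S_{r/2}$ and $t_*\le t\le\min(t_*+2\tau,TN^2)$.*

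*Proof.* Let $\nu$ be obtained by freezing $\lambda_x(t_*)$ on each component of $\Lambda$. For $x\in\Lambda$, the function
$$g=P_{t-t_*}1_{\{|\phi_x|>\frac12\log N\}}$$
takes values in $[0,1]$, and $\nu(g)$ is negligible by invariance. Apply Theorem 3.1 to the event $\{g>\nu(g)^{1/2}\}$. This shows that $\mathbb P(|\phi'_x(t)|>\frac12\log N)=\mathbb Eg(\phi(t_*))$ is negligible.

By Lemma 2.3 and the bound on $\sigma$ from Subsection 3.5, all spins of $\phi$ and $\phi'$ are therefore bounded by $\log N$ on the whole interval, outside an event of negligible probability. Off that event, $\delta_j(t)=\max_{x\in S_{r-j}}|\phi_x(t)-\phi'_x(t)|$ satisfies $\delta_0\le2\log N$ and
$$\delta_j(t)\le C(\log N)^p\int_{t_*}^t\delta_{j-1}(s)\,ds\qquad(j\ge1).$$
Hence $\delta_j\le2\log N\,(C\tau(\log N)^p)^j/j!$. Since $r=\ell_0\tau$, this is negligible for $j=\lfloor r/2\rfloor$. On the exceptional event we use the moment bound of Lemma 2.3 and Hölder's inequality. ∎

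## References

[1] L. Ambrosio, N. Gigli and G. Savaré. *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser, 2008.

[2] M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40, 1987.

[3] D. Bakry, I. Gentil and M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014.

[4] S. Bowong, A. Emakoua and E. Pardoux. A spatial stochastic epidemic model: law of large numbers and central limit theorem. arXiv preprint, 2020.

[5] T. Brox and H. Rost. Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities. *Ann. Probab.* 12, 1984.

[6] C.-C. Chang and H.-T. Yau. Fluctuations of one dimensional Ginzburg–Landau models in nonequilibrium. *Comm. Math. Phys.* 145, 209–234, 1992.

[7] A. De Masi and E. Presutti. *Mathematical Methods for Hydrodynamic Limits*. Lecture Notes in Math. 1501, Springer, 1991.

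[8] B. Fernandez and S. Méléard. A Hilbertian approach for fluctuations on the McKean–Vlasov model. *Stochastic Process. Appl.* 71, 1997.

[9] H. Föllmer. Time reversal on Wiener space. In *Stochastic Processes – Mathematics and Physics*, Lecture Notes in Math. 1158, Springer, 1986.

[10] J. Fritz. On the hydrodynamic limit of a Ginzburg–Landau lattice model. *Probab. Theory Related Fields* 81, 291–318, 1989.

[11] M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. *Comm. Math. Phys.* 118, 31–59, 1988.

[12] R. Holley and D. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. *Comm. Math. Phys.* 55, 1977.

[13] E. Janvresse, C. Landim, J. Quastel and H.-T. Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. *Ann. Probab.* 27, 1999.

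[14] M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526, 2018.

[15] C. Kipnis and C. Landim. *Scaling Limits of Interacting Particle Systems*. Springer, 1999.

[16] O. A. Ladyženskaja, V. A. Solonnikov and N. N. Ural'ceva. *Linear and Quasi-linear Equations of Parabolic Type*. Amer. Math. Soc., 1968.

[17] C. Landim and S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897, 2026.

[18] C. Landim and H.-T. Yau. Convergence to equilibrium of conservative particle systems on $\mathbb Z^d$. *Ann. Probab.* 31, 2003.

[19] K. Ravishankar. Fluctuations from the hydrodynamical limit for the symmetric simple exclusion in $\mathbb Z^d$. *Stochastic Process. Appl.* 42, 1992.

[20] H. Spohn. *Large Scale Dynamics of Interacting Particles*. Springer, 1991.

[21] H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* 22, 1991.

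[22] M. Zhu. Equilibrium fluctuations for one-dimensional Ginzburg–Landau lattice model. *Nagoya Math. J.* 117, 1990.
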